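\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Fixed points of Y-systems and the ultraviolet expansion]{Positive fixed points of Y-systems and Zamolodchikov's ultraviolet expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Building on the study by de Saint Germain and Lu of linearizations at positive fixed points, we prove Al.\,B.~Zamolodchikov's conjecture on the ultraviolet expansion of the thermodynamic Bethe ansatz. For every pair of simply laced Dynkin diagrams and all masses, the scaling function decreases strictly between two explicit rational numbers. Near the origin it is the sum of an explicit bulk term and a convergent series in a fractional power of the scale. The leading power in this series is determined by the smallest cluster exponent, which we show to be $2$.
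\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
In \cite{Za2}, Al.\,B.~Zamolodchikov attached a $Y$-system to each simply laced Dynkin diagram and observed that its solutions are periodic. Periodicity was proved by Fomin and Zelevinsky \cite{FZ-Y}, and for pairs of diagrams by Keller \cite{Ke}. For Zamolodchikov, however, it was a means to an end. The $Y$-system comes from the thermodynamic Bethe ansatz (TBA), a nonlinear integral equation depending on a length $r>0$. Its solution defines a \emph{scaling function} $c(r)$, the normalized ground state energy of a quantum field theory on a circle. For a diagram with Coxeter number $h>2$, Zamolodchikov argued that the period should force a convergent expansion
\begin{equation}\label{eq:conj}
c(r)=c_0+b\,r^2+\sum_{n\ge1}c_{2n}\,r^{4hn/(h+2)}\qquad(r\to0),
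\end{equation}
as conformal perturbation theory requires. This prediction has been tested numerically \cite{Za1,KM} and extended to pairs of diagrams \cite{Za3,RTV,QRT}. But periodicity concerns the spectral variable at fixed $r$, and by itself says nothing about the dependence on $r$. We know of no earlier proof of such an expansion, except for the free fermion, where $c(r)$ is an explicit integral.

In this paper we prove it for all pairs of diagrams. Our starting point is the idea of de Saint Germain and Lu \cite{dSGL} to study a periodic cluster transformation through its linearization at its unique positive fixed point. For small $r$ the solution of the TBA equation stays near that fixed point on a long interval, and the expansion is governed by what happens there.

\subsection{Statements of main results}
Let $X$ and $X'$ be connected Dynkin diagrams of type $A$, $D$ or $E$, with Coxeter numbers $h,h'$ and adjacency matrices $G,G'$. We identify a diagram with its set of vertices, and set
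\[
I=X\times X',\quad \Gamma=G\otimes1,\quad \Gamma'=1\otimes G',\quad N=h+h',\quad \gamma=2\cos\frac\pi h,\quad\gamma'=2\cos\frac{\pi}{h'} .
\]
Let $\psi_X,\psi_{X'}$ be positive eigenvectors of $G,G'$; their eigenvalues are $\gamma,\gamma'$. Fix nonzero vectors $\mu^\pm\in\RR_{\ge0}^{X'}$ and define the \emph{masses} $m^\pm=\psi_X\otimes\mu^\pm$. The \emph{TBA equation} for $\ve:\RR\to\RR^I$ is
\begin{equation}\label{eq:TBA}
\ve=\nu+\Phi*\log(1+e^{-\ve}),\qquad \nu(\theta)=\frac r2\left(m^+e^{\theta}+m^-e^{-\theta}\right),
\end{equation}
where $\Phi$ has Fourier transform $(\Gamma-\Gamma')(2\cosh(\pi k/h)-\Gamma)^{-1}$ and $\ve-\nu$ is required to be bounded and continuous. The scaling function is
\[
c(r)=\frac{3r}{\pi^2}\int_\RR e^\theta\,m^+\cdot\log(1+e^{-\ve(\theta)})\,d\theta .
\]
If $m^+=m^-$, this is the usual effective central charge. In general the latter is the average of $c(r)$ and of the same function with $m^+$ and $m^-$ exchanged. The case $X'=A_1$ is that of \cite{Za2}. Zero entries in $\mu^\pm$ give magnonic systems and massless flows.

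For $Z\subset X'$, set $\sigma(Z)=\sum_{Z'}|X||Z'|\,h(Z')/(h+h(Z'))$, where $Z'$ runs over the connected components of $Z$ and $h(Z')$ is the Coxeter number. Let $Z^\pm\subset X'$ be the zero set of $\mu^\pm$.

\medskip\noindent
{\bf Theorem A} (\S\ref{ss:contraction}, Proposition \ref{p:limits} and \S\ref{ss:end}). {\it Equation \eqref{eq:TBA} has a unique solution for every $r>0$. The function $c$ is real analytic and strictly decreasing, with
\[
c(0^+)=\sigma(X')-\sigma(Z^+)\qquad\text{and}\qquad c(\infty)=\sigma(Z^-)-\sigma(Z^+\cap Z^-).
\]}

Let $\Pi$ be the orthogonal projection of $\RR^I$ onto $\ker(\gamma-\Gamma')$, and set
\[
b=-\frac{3\sin(\pi/h)}{\pi h}\;m^+\cdot(\gamma-\Gamma')^{-1}(1-\Pi)m^-,\qquad b'=\frac{3h'}{\pi^2N}\;m^+\cdot\Pi m^- .
\]
Let $\omega$ be the permutation of $I$ given on each factor by the diagram involution $-w_0$.

\medskip\noindent
{\bf Theorem B} (Theorem \ref{t:conv}). {\it There is $r_0>0$ such that the following hold for $0<r<r_0$.

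1) One has a convergent expansion
\[
c(r)=b\,r^2+b'\,r^2\log r+\sum_{n\ge0}c_n\,r^{2hn/N}.
\]

2) If $m^+$ and $m^-$ are $\omega$-invariant, which is automatic for $X'=A_1$, then $c_n=0$ for odd $n$.

3) For each $\theta\ge0$, the vector $\ve(\theta+\log(2/r))$ is a convergent power series in $r^{2h/N}$.}

\medskip\noindent
{\bf Theorem C} (Theorem \ref{t:lead}). {\it One has $c_1=0$. If $h\neq h'$, then $c_2$ is nonzero and has the sign of $h-h'$. If $h=h'$, then $b'>0$.}

\medskip
Thus \eqref{eq:conj} holds, and for $h\neq h'$ the first nonconstant power in the series is exactly $r^{4h/N}$. This is the power $r^{4(1-\Delta)}$ predicted for a perturbation of conformal weight $\Delta=h'/N$. We do not compute the $c_n$ for $n\ge2$, nor compare them with the integrals of conformal perturbation theory.

Existence and uniqueness for a single diagram are due to Hilfiker and Runkel \cite{HR}, who used a contraction argument, as we do; see also \cite{FKS}. The limits in Theorem A and bulk terms of the above kind have long been derived heuristically \cite{Za1,KM,Za3,QRT}. Our proof of the limits is a rigorous form of that derivation, combined with Nakanishi's dilogarithm identity \cite{Na1}. Analytic continuation of TBA equations in $r$ was used by Dorey and Tateo \cite{DT} to find excited states.

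\begin{remark}
A tadpole diagram $T_n$ is the quotient of $A_{2n}$ by its symmetry. By uniqueness, symmetric masses give symmetric solutions, so the theorems also cover tadpoles. For example, the Lee--Yang scaling function is one half of that for $(A_2,A_1)$.\hfill$\diamond$
\end{remark}

\subsection{The smallest cluster exponent}
The $T$-system of $(X,X')$ has a unique constant positive solution. Its linearization there has the form $x(n+1)+x(n-1)=M^0x(n)$ for a nonnegative matrix $M^0$ (see \S\ref{ss:back}). For $X'=A_1$, the main theorem of \cite{dSGL} amounts to saying that the eigenvalues of $M^0$ are $2\cos(\pi d_j/N)$, where $2=d_1\le d_2\le\cdots$ are the degrees of the Weyl group. The $d_j$ are called \emph{cluster exponents} there; a related notion is due to Mizuno \cite{Mi}. We need only the smallest exponent, but for all pairs, and we find it by a uniform convexity argument.

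\medskip\noindent
{\bf Theorem D} (Theorem \ref{t:exp}). {\it The spectral radius of $M^0$ is $2\cos(2\pi/N)$.}

\subsection{Main steps in the proofs of Theorem B and Theorem C}
Put $t=2\log(2/r)$. In \S\ref{s:TBA} we rewrite \eqref{eq:TBA} as a monotone contraction. For large $t$, its solution is close to the fixed point on a \emph{plateau} of length about $t$, and there it continues far into the complex $\theta$-plane.

In \S\ref{s:conv} we bend the contour of integration inside the plateau. This continues $c$ holomorphically in $t$ to a wide half-strip. When the bend equals one period of the $Y$-system, the bent equation is solved by cutting the real solution in the plateau and regluing it with a shift. The gluing has a linear defect, computed in \S\ref{ss:mono}, which produces the bulk term. What remains is periodic and bounded in $t$, hence a convergent power series.

In \S\ref{s:lead} we estimate $dc/dt$ by following a positive solution of the linearized equation across the plateau. By Theorem D, it decays at the rate $2h/N$.

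\subsection{Notational conventions}
We write $s=\pi/h$, $B=\Gamma-\Gamma'$ and $\psi=\psi_X\otimes\psi_{X'}$. Functions, products and inequalities of vectors are taken entrywise, $u\cdot v=\sum_ju_jv_j$, and $T^\Gamma=\exp(\Gamma\log T)$. We set $L(\ve)=\log(1+e^{-\ve})$, with the principal branch for complex $\ve$. For a vector $p$, viewed as a diagonal matrix, set
\[
M_p=(1-p)\Gamma+p\Gamma'=\Gamma-pB .
\]
The norm of a vector is $\|v\|=\max_j|v_j|/\psi_j$, and that of a function is the supremum of this. With $\varrho=\max(\gamma,\gamma')/2<1$, one has $\|M_pv\|\le2\varrho\|v\|$ for $p\in[0,1]^I$. For sequences we write $Sw(n)=w(n+1)+w(n-1)$, and for functions $Sw(\theta)=w(\theta+is)+w(\theta-is)$. The constants implied by $\lesssim$, $\gtrsim$ and $O(\cdot)$ never depend on $t$ or $\theta$.

\section{$Y$-systems near the positive fixed point}

\subsection{Periodicity and positivity}\label{ss:back}
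The $Y$-system and the $T$-system of $(X,X')$ are
\[
Y(n+1)Y(n-1)=(1+Y(n))^{\Gamma}(1+Y(n)^{-1})^{-\Gamma'},\qquad T(n+1)T(n-1)=T(n)^\Gamma+T(n)^{\Gamma'}.
\]
Each splits by parity into two copies of the bipartite mutation sequence of the square product of $X$ and $X'$. We use the following known facts.

\begin{theorem}\label{t:known}
1) {\rm\cite{LS}} Each $T_j(n)$ is a Laurent polynomial with nonnegative coefficients in the entries of $T(0)$ and $T(1)$.

2) {\rm\cite[Propositions 3.13 and 5.1]{FZ-IV}} There are subtraction-free Laurent polynomials $F_j(n)$ (the $F$-polynomials) and Laurent monomials $Q_j(n)$ in the entries of $Y(0)$ and $Y(1)$ such that $F(0)=F(1)=1$ and
\[
F(n+1)F(n-1)=Q(n)\,F(n)^\Gamma\,(1+Y(n)^{-1}).
\]

3) {\rm\cite{Ke,IIKNS,IIKKN}; see also \cite{Ch}.} One has $Y(n+N)=\omega Y(n)$, $T(n+N)=\omega T(n)$ and $F(n+N)=\omega F(n)$.

4) {\rm\cite{Na1}} The positive constant solution $Y$ satisfies $\frac6{\pi^2}\sum_j\mathcal L\bigl(\frac1{1+Y_j}\bigr)=|I|\,h'/N$, where $\mathcal L$ is the Rogers dilogarithm.
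\end{theorem}

Consider more generally the system
\begin{equation}\label{eq:disc}
Sw=\Gamma w+L(\nu+Bw),\qquad S\nu=\Gamma\nu .
\end{equation}
Then $\ve=\nu+Bw$ satisfies $S\ve=\Gamma\ve+BL(\ve)$, so $Y=e^\ve$ solves the $Y$-system. For $\nu=0$, \eqref{eq:disc} is the $T$-system for $T=e^w$.

The map $w\mapsto\frac12\log(e^{\Gamma w}+e^{\Gamma'w})$ has derivative of the form $\frac12M_p$, so it is a contraction of $\RR^I$. Its fixed point $w^0$ gives the unique constant positive solution of the $T$-system. Set $p^0=1/(1+e^{Bw^0})$ and $M^0=M_{p^0}$. The linearized $T$-system is $Sx=M^0x$. As $I$ is connected, $M^0$ has positive left and right eigenvectors $\ell$ and $v$ for its spectral radius $\rho$, unique up to scale, and $0\le\rho\le2\varrho<2$.

We will also use the scalar recurrence
\begin{equation}\label{eq:scalar}
S\tau=\gamma\max(\tau,0)+\gamma'\min(\tau,0).
\end{equation}
For $\alpha\in\{0,\frac12\}$, it has the $N$-periodic solution $\tau_\alpha$ given by
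\[
\tau_\alpha(n)=\frac{\sin(\pi(n-\alpha)/h)}{\sin(\pi(1-\alpha)/h)}\ \ (1\le n\le h),\qquad
\tau_\alpha(h+n)=-\frac{\sin(\pi(n-\alpha)/h')}{\sin(\pi(1-\alpha)/h')}\ \ (1\le n\le h').
\]
Indeed, each formula remains valid one step beyond both ends of its range.

\subsection{The smallest exponent}

\begin{theorem}\label{t:exp}
One has $\rho=2\cos(2\pi/N)$.
\end{theorem}

\begin{proof}
The $T$-system is symmetric in $X$ and $X'$, so we may assume $\gamma\ge\gamma'$. Take $\alpha=\frac12$ for $h$ even and $\alpha=0$ for $h$ odd. Then $\tau_\alpha$ attains its maximum at exactly two consecutive residues modulo $N$. After shifting and scaling, we obtain a solution $\tau$ of \eqref{eq:scalar} with $\tau(0)=\tau(1)=1$ and $\tau(n)<1$ for $2\le n\le N-1$.

Let $w(n;A)$ solve \eqref{eq:disc} with $\nu=0$ and $w(0;A)=w(1;A)=w^0+A\psi$. By 1) of Theorem \ref{t:known}, each entry of $w(n;A)$ is convex in $A$. By induction on $n$, we have $w(n;A)/A\to\tau(n)\psi$ as $A\to+\infty$. Hence $\partial_Aw(n;0)\le\tau(n)\psi$.

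Normalize $\ell\cdot\psi=1$ and set $x(n)=\ell\cdot\partial_Aw(n;0)$. Then $Sx=\rho x$, $x(0)=x(1)=1$ and $x\le\tau$. Writing $\rho=2\cos\vartheta$ with $0<\vartheta\le\pi/2$, we get
\[
x(n)=\frac{\cos(\vartheta(n-\frac12))}{\cos(\vartheta/2)} .
\]
Since $\ell$ is $\omega$-invariant, $x$ has period $N$ by 3) of Theorem \ref{t:known}. So $\vartheta=2\pi k/N$ with $1\le k\le N/4$. If $k\ge2$, an integer $n$ nearest to $\frac12+\frac Nk$ satisfies $2\le n\le N-1$ and $x(n)\ge1>\tau(n)$. This is a contradiction, so $k=1$.
\end{proof}

\subsection{Monodromy in the presence of masses}\label{ss:mono}
From now on, either $N_*=2N$, or $N_*=N$ and all vectors are required to be $\omega$-invariant. In both cases $Y$ has period $N_*$ and $F(N_*)=1$. Set $P=iN_*s$, and let $V$ be the complex $\gamma$-eigenspace of $\Gamma$. For $m\in V$, define
\begin{equation}\label{eq:D}
D_\pm m=(1-e^{\pm P})(\gamma-\Gamma')^{-1}(1-\Pi)m\ \pm\ \frac{h'P}{2Ns\sin s}\,\Pi m\ \in V .
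\end{equation}

\begin{proposition}\label{p:mono}
1) For $m\in V$, one has $(1-e^P)\Pi m=0$. Hence $BD_\pm m=(1-e^{\pm P})m$.

2) Let $(w,\nu)$ be a complex solution of \eqref{eq:disc} whose values at $n=0,1$ are close enough to $(w^0,0)$. If $\nu(n)=e^{ins}a^++e^{-ins}a^-$ with $a^\pm\in V$, then
\[
w(N_*)-w(0)=D_+a^++D_-a^- .
\]
\end{proposition}

\begin{proof}
The vectors $\ve$ and $\nu$ have the same orthogonal projection to $\ker B$. So every solution of $S\nu=\Gamma\nu$ with values in $\ker B$ has period $N_*$. Applying this to $e^{ins}\Pi m$ gives 1).

For 2), first consider all real solutions of \eqref{eq:disc}. By 2) of Theorem \ref{t:known}, we have $(S-\Gamma)(w-\log F)=-\log Q$. The right side is linear in the initial data $w(0),w(1),\nu(0),\nu(1)$. Since $F(N_*)=1$, the vector $d=w(N_*)-w(0)$ is also linear in these data. By analytic continuation, the same linear formula gives $d$ for complex data near $(w^0,0)$.

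To find this formula, we multiply real data by $A$ and let $A\to+\infty$. This replaces $L(\ve)$ by $\max(-\ve,0)$ and does not change $d/A$. The resulting system has solutions with $\ve(n)=\tau_{1/2}(n)\psi$, and $\tau_{1/2}$ never vanishes. Let $\kappa_n=1$ if $\tau_{1/2}(n)<0$, and $\kappa_n=0$ otherwise. On an open set of data, and hence by linearity for all data, $d$ is therefore computed by the linear recurrence
\[
(S-\Gamma)w(n)=-\kappa_n\,\ve(n).
\]
This sign pattern is the one found in \cite{Na1}.

Now decompose $d$ along the joint eigenspaces of $\Gamma$ and $\Gamma'$. Where $B\ne0$, the periodicity of $\ve$ gives $Bd=\nu(0)-\nu(N_*)$. This is the first term of \eqref{eq:D}.

On an eigenspace in $\ker B$ we have $\ve=\nu$, and the homogeneous solutions have period $N_*$. So the component of $d$ vanishes if that of $\nu$ does. What remains is the component $\nu(n)=e^{\pm ins}\Pi a^\pm$ with $\Pi a^\pm\neq0$. In this case $e^P=1$ by 1), and variation of constants shows that its contribution to $d$ is
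\[
\sum_{n=1}^{N_*}\kappa_n\frac{\sin ns}{\sin s}\,e^{\pm ins}\,\Pi a^\pm=\pm\sum_{n=1}^{N_*}\kappa_n\frac{e^{\pm2ins}-1}{2i\sin s}\,\Pi a^\pm .
\]
The $n$ with $\kappa_n=1$ form $N_*/N$ blocks of $h'$ consecutive integers. As $e^{2ih's}=1\neq e^{2is}$, the terms $e^{\pm2ins}$ cancel in each block. This leaves the second term of \eqref{eq:D}.
\end{proof}

\section{The TBA equation and its scaling function}\label{s:TBA}

\subsection{A monotone contraction}\label{ss:contraction}
Let $K(\theta)=1/(4s\cosh(h\theta/2))$. Its Fourier transform is $1/(2\cosh sk)$, and
\begin{equation}\label{eq:Kexp}
\int_\RR K(\theta)e^{\kappa\theta}\,d\theta=\frac1{2\cos s\kappa}\qquad(|\kappa|<h/2).
\end{equation}

\begin{lemma}\label{l:contr}
For continuous $\chi:\RR\to[0,1]^I$, the equation
\begin{equation}\label{eq:w}
w=K*\log\left(e^{\Gamma w}+\chi\,e^{\Gamma'w}\right)
\end{equation}
has a unique bounded solution $w[\chi]$. It is nondecreasing in $\chi$, and $0\le w[\chi]\le w^0$. If $\chi_k\to\chi$ pointwise, then $w[\chi_k]\to w[\chi]$ locally uniformly.
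\end{lemma}

\begin{proof}
The right side of \eqref{eq:w} is nondecreasing in $w$ and $\chi$. Its derivative in $w$ has the form $K*M_p$, of norm at most $\varrho$. This gives existence, uniqueness and monotonicity. The bounds follow from $w[0]=0$ and $w[1]=w^0$. Since $K'$ is integrable, the $w[\chi_k]$ are uniformly Lipschitz. By dominated convergence, each of their limit points solves \eqref{eq:w} for $\chi$.
\end{proof}

Set $t=2\log(2/r)$. After translating $\theta$ by $\log(2/r)$, the driving term in \eqref{eq:TBA} becomes
\[
\nu_t(\theta)=m^+e^\theta+\nu^-(\theta),\qquad \nu^-(\theta)=m^-e^{-\theta-t}.
\]
We have $\Phi=BH$, where $H=\sum_{k\ge0}\Gamma^kK^{*(k+1)}$. The substitutions $w=H*L(\ve)$ and $\ve=\nu_t+Bw$ therefore identify \eqref{eq:TBA} with \eqref{eq:w} for $\chi=e^{-\nu_t}$, that is, with
\begin{equation}\label{eq:wt}
w=K*\bigl(\Gamma w+L(\nu_t+Bw)\bigr).
\end{equation}
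This proves the first assertion of Theorem A. We denote the solution by $w_t$, and write $\ve_t=\nu_t+Bw_t$, $p=1/(1+e^{\ve_t})$ and $M=M_p$. Since $w_t$ is uniformly bounded,
\begin{equation}\label{eq:pbound}
L(\ve_t)\lesssim e^{-\nu_t},\qquad e^{-\nu_t}\lesssim p\lesssim e^{-\nu_t},\qquad 1-p\gtrsim1 .
\end{equation}
The scaling function is $c(r)=\frac6{\pi^2}E(t)$, where
\[
E(t)=\int_\RR e^\theta\,m^+\cdot L(\ve_t)\,d\theta .
\]

\begin{lemma}\label{l:deriv}
The function $E$ is real analytic. The derivative $f=\partial_tw_t$ satisfies $0\le f\lesssim1$ and
\begin{equation}\label{eq:f}
f=K*(Mf+p\nu^-),
\end{equation}
and one has
\begin{equation}\label{eq:Eprime}
E'(t)=\int_\RR e^\theta\,m^+\cdot p\,(\nu^--Bf)\,d\theta=2s\sin s\lim_{\theta\to+\infty}e^\theta\,m^+\cdot f(\theta)\ \ge0 .
\end{equation}
\end{lemma}

\begin{proof}
The map $t\mapsto e^{-\nu_t}$ is holomorphic for $|\Im t|<\pi/2$, with values in the bounded continuous functions. The implicit function theorem applied to \eqref{eq:w} gives the analyticity of $w_t$ and of $E$. Differentiation gives \eqref{eq:f} and the first equality in \eqref{eq:Eprime}. The bounds on $f$ follow by iterating \eqref{eq:f}, because $0\le p\nu^-\lesssim1$.

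As $\Gamma m^+=\gamma m^+$, we have $m^+\cdot f=H_\gamma*\bigl(m^+\cdot p(\nu^--Bf)\bigr)$. Here
\[
H_\gamma(\theta)=\frac{\sinh((h-1)\theta)}{2s\sin s\,\sinh(h\theta)}
\]
is the function with Fourier transform $1/(2\cosh sk-\gamma)$. The function $e^\theta H_\gamma(\theta)$ is bounded and tends to $1/(2s\sin s)$ as $\theta\to+\infty$. Dominated convergence gives the second equality.
\end{proof}

\subsection{The two limits}

\begin{proposition}\label{p:limits}
The limits $c(0^+)$ and $c(\infty)$ are as stated in Theorem A.
\end{proposition}

\begin{proof}
As $t\to+\infty$, respectively $t\to-\infty$, the function $e^{-\nu_t}$ tends to $\chi=\mathbf 1_{X\times Z}\exp(-m^+e^\theta)$ with $Z=X'$, respectively $Z=Z^-$. Put $w=w[\chi]$ and $L=\log(1+\chi e^{-Bw})$, so that $w=H*L$. By Lemma \ref{l:contr} and \eqref{eq:pbound}, $E(t)$ tends to $E_Z=\int e^\theta m^+\cdot L\,d\theta$.

Since $\chi$ is nonincreasing in $\theta$, so is $w$. Hence $w'$ and $L'$ are integrable. The kernel $BH$ is even and takes symmetric values, so
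\[
\int L\cdot Bw'=\int Bw\cdot L'=\tfrac12\,[\,L\cdot Bw\,]_{-\infty}^{\infty}.
\]
For $j\in X\times Z$, put $\ve_j=m_j^+e^\theta+(Bw)_j$. For the other $j$ we have $L_j=0$. Then
\[
E_Z=\sum_{j\in X\times Z}\int\bigl(\ve_j'-(Bw')_j\bigr)L_j=\sum_{j\in X\times Z}\Bigl[\operatorname{Li}_2(-e^{-\ve_j})-\tfrac12L_j\,(Bw)_j\Bigr]_{-\infty}^{\infty}.
\]
At an end where $\ve_j$ stays finite, the bracket equals $-\mathcal L(1/(1+e^{\ve_j}))$ by Landen's identity. At an end where $\ve_j\to\infty$, it vanishes.

By Lemma \ref{l:contr}, $w$ tends at $-\infty$ to $w[\mathbf 1_{X\times Z}]$. This constant vanishes off $X\times Z$, and on each component $Z'$ of $Z$ it is the fixed point for the pair $(X,Z')$. The same holds at $+\infty$, with $Z\cap Z^+$ in place of $Z$. By 4) of Theorem \ref{t:known}, we get $\frac6{\pi^2}E_Z=\sigma(Z)-\sigma(Z\cap Z^+)$.
\end{proof}

\subsection{The plateau}
Set $R=3Ns$.

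\begin{lemma}\label{l:plateau}
1) There is $\eta>0$ such that $w_t$ extends holomorphically to the strip $|\Im\theta|<s+\eta$, where it is bounded uniformly in $t$. On $\RR$ it satisfies
\begin{equation}\label{eq:diff}
Sw_t=\Gamma w_t+L(\nu_t+Bw_t).
\end{equation}

2) For every $\delta>0$ there is $a>0$ with the following property. For $t>2a$, the function $w_t$ extends further to the rectangle
\[
-t+a<\Re\theta<-a,\qquad |\Im\theta|<R,
\]
where $\|w_t-w^0\|<\delta$ and $\|\nu_t\|<\delta$. There \eqref{eq:diff} holds whenever all its terms are defined.
\end{lemma}

\begin{proof}
By \eqref{eq:w}, $w_t$ and $w_t'$ are holomorphic and uniformly bounded for $|\Im\theta|\le s/2$. The derivative of $e^{-\nu_t}$ is uniformly bounded for $|\Im\theta|\le1$. On $\RR$, the entries of $e^{\Gamma w_t}+e^{\Gamma'w_t-\nu_t}$ are at least $1$ and uniformly bounded. So their logarithms are holomorphic and uniformly bounded on some strip $|\Im\theta|\le2\eta$, with $\eta<s/4$. Moving the line of integration in \eqref{eq:w} to $\RR\pm2i\eta$ gives the extension in 1). Since $K(\theta+is)=-K(\theta-is)$, the residue theorem gives \eqref{eq:diff}.

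Suppose that $x\to-\infty$ and $x+t\to+\infty$. By Lemma \ref{l:contr}, $w_t(x+\cdot)\to w^0$ on $\RR$. By Vitali's theorem, the convergence is locally uniform on $|\Im\theta|<s+\eta$. This proves 2) for $|\Im\theta|\le s+\eta/2$. Equation \eqref{eq:diff} then extends $w_t$ upwards and downwards by $s$ at a time. Only finitely many steps are needed, and each keeps $w_t$ close to $w^0$, because $(w^0,0)$ solves \eqref{eq:disc}.
\end{proof}

\section{Convergence of the ultraviolet expansion}\label{s:conv}

\subsection{Bending the contour}
Fix a large real $t_0$. Let $\zeta:\RR\to[0,1]$ be the continuous function that is $1$ for $x\le-2t_0/3$, is $0$ for $x\ge-t_0/3$, and is affine in between. For complex $t$ with $|t-t_0|<R$, set
\[
z_t(x)=x-(t-t_0)\zeta(x).
\]
Pulling back equation \eqref{eq:wt} from the contour $z_t(\RR)$ gives the equation $u=\mathcal T_tu$, where
\[
\mathcal T_tu(x)=\int_\RR K\bigl(z_t(x)-z_t(y)\bigr)\Bigl(\Gamma u(y)+L\bigl(\nu_t(z_t(y))+Bu(y)\bigr)\Bigr)z_t'(y)\,dy .
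\]

\begin{proposition}\label{p:bend}
There are $\delta_0,t_1>0$ such that, for $t_0\ge t_1$ and $|t-t_0|<R$, the map $\mathcal T_t$ has a unique fixed point $u_t$ in the complex ball $\|u-w_{t_0}\|\le\delta_0$. It is holomorphic in $t$, and $u_t=w_t\circ z_t$ for real $t$. The formula
\begin{equation}\label{eq:Ecx}
E(t)=\int_\RR e^{z_t(y)}\,m^+\cdot L\bigl(\nu_t(z_t(y))+Bu_t(y)\bigr)\,z_t'(y)\,dy
\end{equation}
extends $E$ to a bounded holomorphic function on $\{\Re t>t_1,\ |\Im t|<R\}$.
\end{proposition}

\begin{proof}
We have $z_t'=1+O(1/t_0)$ and $z_t(x)-z_t(y)=(x-y)(1+O(1/t_0))$. The function $K'$ decays exponentially in a sector around the real axis. Hence
\[
\sup_x\int_\RR\bigl|K(z_t(x)-z_t(y))\,z_t'(y)-K(x-y)\bigr|\,dy=O(1/t_0).
\]
Next,
\[
\nu_t(z_t(y))=m^+e^{y-(t-t_0)\zeta(y)}+m^-e^{-y-t_0-(t-t_0)(1-\zeta(y))}.
\]
The first term depends on $t$ only for $y\le-t_0/3$, and the second only for $y\ge-2t_0/3$. So $\nu_t\circ z_t=\nu_{t_0}+O(e^{-t_0/3})$ uniformly on $\RR$.

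For $u$ in the ball, the vector $\ve=\nu_t\circ z_t+Bu$ thus has imaginary part $O(\delta_0+e^{-t_0/3})$. For $p=1/(1+e^\ve)$ we have $|p|+|1-p|\le1/\cos(\Im\ve/2)$. So, for $\delta_0$ small and $t_0$ large, the derivative of $\mathcal T_t$ on the ball has norm at most $(1+\varrho)/2$. Also $\|\mathcal T_tw_{t_0}-w_{t_0}\|=O(1/t_0)$. Hence $\mathcal T_t$ is a contraction of the ball, and $u_t$ is the uniform limit of the functions $\mathcal T_t^k w_{t_0}$, which are holomorphic in $t$.

For real $t$, the function $u_t\circ z_t^{-1}$ is a bounded real solution of \eqref{eq:wt}, so it equals $w_t$. The integrand of \eqref{eq:Ecx} is $O(e^y\exp(-m_*e^y))$, where $m_*$ is the least positive entry of $m^+$. So \eqref{eq:Ecx} is holomorphic on the disc $|t-t_0|<R$ and bounded uniformly in $t_0$. The functions on different discs agree on the real axis, and hence on the overlaps.
\end{proof}

\subsection{Shifting by a period}
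We take $N_*=N$ if $m^\pm$ are $\omega$-invariant, in which case $w_t$ is $\omega$-invariant by uniqueness. Otherwise we take $N_*=2N$. Set
\[
\beta=2s\sin s\;m^+\cdot(\gamma-\Gamma')^{-1}(1-\Pi)m^-,\qquad\beta'=\frac{h'}N\,m^+\cdot\Pi m^-,
\]
and
\begin{equation}\label{eq:J}
J(t)=E(t)+(\beta+\beta't)\,e^{-t}.
\end{equation}

\begin{proposition}\label{p:period}
For all large real $t$, one has $J(t+P)=J(t)$.
\end{proposition}

\begin{proof}
Take $t_0=t$ and $w=w_t$. Let $\mathcal C=z_{t+P}(\RR)$. This contour is real for $\Re\theta\ge-t/3$ and lies on $\RR-P$ for $\Re\theta\le-2t/3$. Let $\mathcal B$ be the closed band between $\mathcal C-is$ and $\mathcal C+is$. Define $\tilde w$ near $\mathcal B$ by
\[
\tilde w(\theta)=\begin{cases}
w(\theta)+e^{-\theta-t}D_-m^-,&\Re\theta>-2t/3-1,\\
w(\theta+P)-e^{\theta}D_+m^+,&\Re\theta<-t/3+1.
\end{cases}
\]
Both expressions are defined, by Lemma \ref{l:plateau}. They agree on the overlap, by 2) of Proposition \ref{p:mono} applied to the sequences $w(\theta+ins)$ and $\nu_t(\theta+ins)$. So $\tilde w$ is holomorphic near $\mathcal B$ and bounded on it.

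By 1) of Proposition \ref{p:mono}, the function $\nu_{t+P}+B\tilde w$ equals $\ve_t(\theta)$ in the first range and $\ve_t(\theta+P)$ in the second. Both correction terms in $\tilde w$ are killed by $S-\Gamma$. Hence \eqref{eq:diff} gives
\begin{equation}\label{eq:tilde}
S\tilde w=\Gamma\tilde w+L(\nu_{t+P}+B\tilde w)\qquad\text{on }\mathcal C .
\end{equation}
For $\theta\in\mathcal C$, integrate $\tilde w(\xi)/\bigl(4is\sinh(h(\xi-\theta)/2)\bigr)$ around $\mathcal B$. The only pole is at $\xi=\theta$, and we get
\[
\tilde w(\theta)=\int_{\mathcal C}K(\theta-\xi)\,S\tilde w(\xi)\,d\xi .
\]
So $\tilde w\circ z_{t+P}$ is a fixed point of $\mathcal T_{t+P}$. Outside $[-2t/3,-t/3]$ it differs from $w$ by $O(e^{-2t/3})$. On that interval, both functions tend uniformly to $w^0$ as $t\to\infty$. For large $t$, Proposition \ref{p:bend} therefore gives
\begin{equation}\label{eq:ident}
u_{t+P}=\tilde w\circ z_{t+P}.
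\end{equation}

Put $\phi=m^+\cdot\tilde w$. By \eqref{eq:Ecx} and \eqref{eq:tilde}, we have $E(t+P)=\int_{\mathcal C}e^\theta(S-\gamma)\phi\,d\theta$. Since $\gamma=e^{is}+e^{-is}$, Cauchy's theorem gives
\[
E(t+P)=\lim_{x\to+\infty}\left(e^{-is}\int_x^{x+is}e^\xi\phi(\xi)\,d\xi+e^{is}\int_x^{x-is}e^\xi\phi(\xi)\,d\xi\right).
\]
The same formula with $m^+\cdot w$ in place of $\phi$ gives $E(t)$. Subtracting and using \eqref{eq:D}, we find
\[
E(t+P)-E(t)=2s\sin s\,(m^+\cdot D_-m^-)\,e^{-t}=\bigl(\beta(1-e^{-P})-\beta'P\bigr)e^{-t}.
\]
Since $\beta'(1-e^{-P})=0$ by 1) of Proposition \ref{p:mono}, this is the claim.
\end{proof}

\begin{theorem}\label{t:conv}
For large $t$, the function $J(t)$ is the sum of a convergent power series in $e^{-2ht/N_*}$. Theorem B holds.
\end{theorem}

\begin{proof}
By Propositions \ref{p:bend} and \ref{p:period}, $J$ is bounded, holomorphic and $P$-periodic on a half-strip of width greater than $|P|$. It is therefore a bounded holomorphic function of $e^{-2\pi t/|P|}=e^{-2ht/N_*}$ on a punctured disc, and the singularity at the origin is removable.

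Now substitute $e^{-t}=r^2/4$ in \eqref{eq:J}. This gives the terms $br^2$ and $b'r^2\log r$, and one further term $-b'r^2\log2$. If $b'\ne0$, then $e^P=1$, so $e^{-t}$ is an integral power of $e^{-2ht/N_*}$ and the further term belongs to the series. This proves 1) and 2) of Theorem B.

For $\theta\ge0$ we have $z_t(\theta)=\theta$. So $\ve_t(\theta)=\nu_t(\theta)+Bu_t(\theta)$ is bounded and holomorphic in $t$ on the same half-strip. It is $P$-periodic by \eqref{eq:ident}, which proves 3).
\end{proof}

\section{The leading coefficient}\label{s:lead}

Set $\kappa=2h/N$, and write $J(t)=\sum_{n\ge0}J_ne^{-n\kappa t/2}$. Theorem \ref{t:exp} says that
\begin{equation}\label{eq:rho}
\rho=2\cos s\kappa .
\end{equation}
By Lemma \ref{l:plateau}, for every $\delta>0$ there is $a>0$ such that
\begin{equation}\label{eq:Mclose}
(1-\delta)M^0\le M(\theta)\le(1+\delta)M^0\qquad\text{for }-t+a\le\theta\le-a .
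\end{equation}
Throughout this section $t$ is large.

We use the following \emph{comparison principle}. Let $\mathcal K$ be an integral operator with nonnegative kernel and norm less than $1$. If $y$ is bounded above, $y\le\mathcal Ky$ on a set $\Omega$, and $y\le0$ off $\Omega$, then $y\le0$. Indeed, $\|\max(y,0)\|\le\|\mathcal K\|\,\|\max(y,0)\|$.

\subsection{An upper bound}

\begin{lemma}\label{l:upper}
If $h\le h'$ and $0<\kappa'<\kappa$, then $E'(t)\lesssim e^{-\kappa't}$.
\end{lemma}

\begin{proof}
Note that $\kappa'<1$. By \eqref{eq:rho}, we can choose $\delta$ with $(1+\delta)\rho<2\cos s\kappa'$. Let $a$ be as in \eqref{eq:Mclose}. The function $\hat f=Mf+p\nu^-$ is uniformly bounded, and it satisfies $f=K*\hat f$ and $\hat f=M(K*\hat f)+p\nu^-$. By \eqref{eq:pbound},
\[
p\nu^-\lesssim\min(1,e^{-\theta-t})\le e^{-\kappa'(\theta+t)} .
\]
Consider
\[
U(\theta)=A\,e^{-\kappa'(\theta+t)}\,v+A'e^{-\kappa't}\,\psi .
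\]
Choose $A$ large, independently of $t$. Then $U\ge\hat f$ for $\theta\le-t+a$. By \eqref{eq:Kexp} and \eqref{eq:Mclose}, we also have $U\ge M(K*U)+p\nu^-$ on $[-t+a,-a]$, for any $A'\ge0$. Since $M(K*\psi)\le\varrho\psi$, this inequality extends to $\theta\ge-a$ once $A'$ is large, again independently of $t$.

The comparison principle gives $\hat f\le U$, so $f\lesssim e^{-\kappa't}(1+e^{-\kappa'\theta})$. By \eqref{eq:pbound} and the integral in \eqref{eq:Eprime},
\[
E'(t)\lesssim e^{-\kappa't}\int_\RR e^\theta(1+e^{-\kappa'\theta})\exp(-m_*e^\theta)\,d\theta ,
\]
and this integral is finite.
\end{proof}

\subsection{A lower bound}

\begin{lemma}\label{l:lower}
Let $h\ne h'$ and $\kappa''>\kappa$. For each large $t$, let $y,\hat y\ge0$ be continuous functions with $y=K*\hat y$ and $\hat y\ge My$. Suppose that $\ell\cdot\hat y(\theta-t)\gtrsim1$ for $\theta$ in each fixed bounded subset of $[0,\infty)$. Then
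\[
\liminf_{\theta\to+\infty}e^\theta\,m^+\cdot y(\theta)\gtrsim e^{-\kappa''t}.
\]
\end{lemma}

\begin{proof}
\emph{Crossing the plateau.} Since $N>4$, we have $\kappa<h/2$. By \eqref{eq:Kexp} and \eqref{eq:rho}, there are $\delta,a'>0$ such that the kernel $K_0=(1-\delta)\rho K\mathbf 1_{[-a',a']}$ satisfies $\int K_0(\theta)e^{\kappa''\theta}d\theta\ge1$. Also $\int K_0<1$. Let $a$ be as in \eqref{eq:Mclose}. The function
\[
U(\theta)=\max\bigl(e^{-\kappa''(\theta+t)}-e^{-\kappa''(t-a)},\,0\bigr)
\]
then satisfies $U\le K_0*U$, and it vanishes for $\theta\ge-a$.

By \eqref{eq:Mclose}, the function $\varphi=\ell\cdot\hat y$ satisfies $\varphi\ge K_0*\varphi$ on $[-t+a,-a]$. By hypothesis, $\varphi\gtrsim U$ on $[-t+a,-t+a+a']$. The comparison principle on $[-t+a,\infty)$ gives $\varphi\gtrsim U$ there. In particular, $\varphi\gtrsim e^{-\kappa''t}$ on $[-a-2,-a-1]$.

\emph{Spreading to all entries.} As $K>0$, some entry of $y$ is $\gtrsim e^{-\kappa''t}$ on any fixed bounded interval. On such an interval, $M\gtrsim\Gamma+\Gamma'$ by \eqref{eq:pbound}. The graph $I$ is connected and has an edge. Applying $\hat y\ge My$ and $y=K*\hat y$ a bounded number of times, we see that all entries of $y$ and $\hat y$ are $\gtrsim e^{-\kappa''t}$ on any fixed interval $[0,A]$.

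\emph{The tail.} If $h=2$, then $K=1/(2\pi\cosh\theta)$, and the claim follows from $y=K*\hat y$. Let $h\ge3$ and $\phi=m^+\cdot y$. By \eqref{eq:pbound}, there is a function $q$, independent of $t$, with the following properties: $0\le q\le1-p_j$ whenever $m_j^+>0$; $q=0$ for $\theta<0$; and $1-q\lesssim\exp(-m_*e^\theta)$. Then $\phi\ge\gamma K*(q\phi)$.

Put $W(\theta)=e^{-\theta}+e^{-5\theta/4}$. Since $K(\theta)\lesssim e^{-h\theta/2}$ and $5/4<h/2$, formula \eqref{eq:Kexp} gives
\[
\gamma K*(qW)=e^{-\theta}+\frac{\cos s}{\cos(5s/4)}\,e^{-5\theta/4}+O(e^{-h\theta/2}).
\]
So $W\le\gamma K*(qW)$ on $[A,\infty)$ for some $A$. We already know that $\phi\gtrsim e^{-\kappa''t}W$ on $[0,A]$. The comparison principle extends this to $[0,\infty)$.
\end{proof}

\subsection{End of the proofs}\label{ss:end}

\begin{theorem}\label{t:lead}
One has $J_1=0$. If $h\neq h'$, then $(h-h')J_2>0$. Theorem C holds.
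\end{theorem}

\begin{proof}
Suppose that $h\le h'$. Lemma \ref{l:upper} with $\kappa/2<\kappa'<\kappa$ gives $J'(t)=O(e^{-\kappa't})$, so $J_1=0$. If $h<h'$, apply Lemma \ref{l:lower} to $y=f$ and $\hat y=Mf+p\nu^-$, with $\kappa<\kappa''<\min(1,3\kappa/2)$. Its hypothesis holds because $\hat y\ge p\nu^-$. By \eqref{eq:Eprime}, we get $E'(t)\gtrsim e^{-\kappa''t}$, and hence $J'(t)\gtrsim e^{-\kappa''t}$. As $J'(t)=-\kappa J_2e^{-\kappa t}+O(e^{-3\kappa t/2})$, this forces $J_2<0$.

Suppose that $h>h'$. Then $\Pi=0$ and $h\ge3$. The function
\[
\bar f(\theta)=(\gamma-\Gamma')^{-1}\nu^-(\theta)
\]
has positive entries, and $B\bar f=\nu^-$. By \eqref{eq:Kexp},
\[
\bar f=K*\Gamma\bar f=K*(M\bar f+p\nu^-).
\]
Since $f$ is obtained by iterating \eqref{eq:f} from $0$, we have $f\le\bar f$. So $y=\bar f-f$ satisfies $0\le y\le\bar f$ and $y=K*(My)$. By \eqref{eq:Eprime},
\[
-J'(t)=\beta e^{-t}-E'(t)=2s\sin s\lim_{\theta\to+\infty}e^\theta\,m^+\cdot y(\theta).
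\]
Thus $0\le-J'(t)\le\beta e^{-t}$. As $\kappa/2<1$, we get $J_1=0$.

Because $f\lesssim1$, there is a fixed $A$ such that $y\gtrsim1$ for $\theta\le-t-A$. Put $\hat y=My$, and note that $\hat y\gtrsim\Gamma y$ by \eqref{eq:pbound}. Using $y=K*\hat y$, we get $\hat y(\theta-t)\gtrsim1$ on every bounded set. Lemma \ref{l:lower} with $\kappa<\kappa''<3\kappa/2$ now gives $-J'(t)\gtrsim e^{-\kappa''t}$, so $J_2>0$.

Finally, $c_n$ is a positive multiple of $J_n$, except possibly for $n=N/h$ when $b'\ne0$. This exception never concerns $n=1$, and it concerns $n=2$ only if $h=h'$. In that case $\Pi m^-$ is a positive multiple of $\psi$, so $b'>0$.
\end{proof}

It remains to prove the strict monotonicity in Theorem A. By Lemma \ref{l:deriv}, $c$ is real analytic and nonincreasing. By Theorems B and C, it is not constant. Hence it is strictly decreasing.

\appendix
\section{Examples}

Table \ref{tab} evaluates Theorems A, B and C for some classical models. We take $\psi_{A_1}=1$, and the last column gives the power $r^{4h/N}$. In order, the rows correspond to the thermal Ising model, the three-state Potts model, the Ising model in a magnetic field, and the massive and massless perturbations of the tricritical Ising model.

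\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$(X,X')$ & masses & $c(0^+)$ & $c(\infty)$ & bulk term & $r^{4h/N}$\\
\hline
$(A_1,A_1)$ & $m^\pm=1$ & $1/2$ & $0$ & $\frac3{2\pi^2}r^2\log r$ & $r^2$\\
$(A_2,A_1)$ & $m^\pm=(1,1)$ & $4/5$ & $0$ & $-\frac{\sqrt3}{\pi}r^2$ & $r^{12/5}$\\
$(E_8,A_1)$ & $m^\pm=m$ & $1/2$ & $0$ & $-\frac{\tan(\pi/30)}{20\pi}(m\cdot m)\,r^2$ & $r^{15/4}$\\
$(A_1,A_2)$ & $m^\pm=(1,0)$ & $7/10$ & $0$ & $0$ & $r^{8/5}$\\
$(A_1,A_2)$ & $m^+=(1,0),\ m^-=(0,1)$ & $7/10$ & $1/2$ & $\frac3{2\pi}r^2$ & $r^{8/5}$\\
\hline
\end{tabular}
\medskip
\caption{Limits, bulk terms and leading powers}\label{tab}
\end{table}

\end{document}
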